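\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\title{Nonquadratic entire solutions of $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $2\le k<n$, we construct a real analytic admissible solution
of $\sigma_k(D^2u)=1$ on $\R^n$ that is not a quadratic polynomial.
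Thus the J\"orgens--Calabi--Pogorelov theorem holds for no $k$-Hessian
equation other than the Monge--Amp\`ere equation. Warren's examples
require $n\ge2k-1$ and grow exponentially; ours cover all dimensions
and have polynomial growth. We also obtain nonquadratic entire
viscosity solutions for every homogeneous concave Hessian operator
whose cone is larger than the positive cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Bernstein problem for the $k$-Hessian equation
\begin{equation}\label{eq:main}
 \sigma_k(D^2u)=1,\qquad D^2u\in\Gamma_k\quad\text{in }\R^n,
\end{equation}
where $\Gamma_k=\{A:\sigma_j(A)>0,\ 1\le j\le k\}$. The question is
whether every solution is a quadratic polynomial. For $k=n$ this is
true, by the theorem of J\"orgens, Calabi and Pogorelov
\cite{Jor,Cal,Pog}.

For $2\le k<n$, rigidity is known under additional hypotheses.
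Bao--Chen--Guan--Ji \cite{BCGJ} assumed convexity and quadratic growth
from below. Chang--Yuan \cite{CY} and Shankar--Yuan \cite{SY} treated
$k=2$ under lower Hessian bounds. Recently Zhou--Zhu \cite{ZZ} settled
the case of convex solutions, and Hu--Jiao \cite{HJ} the case of
admissible solutions with a one-sided growth condition.
In the other direction, Warren \cite{War} found solutions of the form
$|x'|^2e^{t}+h(t)$. They depend on a cancellation that occurs when
$n=2k-1$, and dummy variables extend them to $n\ge2k-1$. To our
knowledge, the problem has remained open for $k<n<2k-1$, starting with
$\sigma_3$ in $\R^4$.

We show that rigidity fails whenever $k<n$. The solutions are limits
of solutions on large balls. Interior gradient estimates reduce the
compactness of such a family to local bounds on its values; see
Trudinger \cite{Tru97}, Chou--Wang \cite{CW}, and the potential
estimates of Liu--Ma--Zang \cite{LMZ} and He \cite{He}. Two
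difficulties remain. The bounds on the values must hold while the
solutions are kept away from the quadratic ones. Moreover, there is no
interior Hessian estimate for $k\ge3$ \cite{Urb}, so the limit could
be singular.

\subsection{Main results}

A function of $x_1,\dots,x_d$ is called \emph{symmetric} if it is
invariant under permutations and sign changes of these variables.

\begin{theorem}\label{thm:main}
Let $2\le k<n$. Equation \eqref{eq:main} has a real analytic solution
$u$ that is not a quadratic polynomial. It is a symmetric function of
$x_1,\dots,x_{k+1}$, and
\begin{equation}\label{eq:growth}
 |u(x)|\le C(1+|x|)^N\quad\text{in }\R^n,
\end{equation}
where $C$ and $N$ depend only on $k$.
\end{theorem}

\begin{corollary}
Let $2\le k\le n$. All smooth solutions of \eqref{eq:main} are
quadratic polynomials if and only if $k=n$. The same is true within
the class of solutions of polynomial growth.
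\end{corollary}

The existence part of the proof uses little about $\sigma_k$. Let
$\Gamma\subset\R^n$ be an open convex permutation invariant cone with
$\Gamma_n\subset\Gamma\subset\Gamma_1$. We identify a cone of
eigenvalues with the corresponding cone of symmetric matrices.
Let $F(A)=f(\lambda(A))$, where
\begin{equation}\label{eq:structure}
\begin{gathered}
 f\in C^\infty(\Gamma)\cap C(\overline\Gamma)
 \text{ is permutation invariant, concave and $1$-homogeneous},\\
 f>0\text{ and }\partial_if>0\text{ in }\Gamma,\qquad
 f=0\text{ on }\partial\Gamma.
\end{gathered}
\end{equation}
A $C^2$ function is \emph{admissible} if its Hessian lies in $\Gamma$.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:structure} and $\Gamma\ne\Gamma_n$. Then
$F(D^2u)=1$ has a locally Lipschitz viscosity solution on $\R^n$
that is not a quadratic polynomial and satisfies \eqref{eq:growth},
with $C$ and $N$ depending on $f$. It is a locally uniform limit of
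smooth admissible solutions on expanding balls.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:general} covers the quotient equations
$\sigma_k/\sigma_l=1$ with $0\le l<k<n$. We prove smoothness only for
$\sigma_k$, and we do not determine the exponent $N$.
For $k=2$ and $n=3$, \eqref{eq:main} is the special Lagrangian
equation with critical phase. Theorem~\ref{thm:main} then gives a
nonflat entire special Lagrangian graph with that phase whose
potential has polynomial growth.
\end{remark}

\subsection{Proof strategy and organization}

It suffices to work in dimension $n=k+1$, where admissible functions
are subharmonic on every two-dimensional plane. On a large ball we
prescribe a multiple of $-\sum x_i^4$ as boundary values. The solution
is then smallest, on each sphere, at the coordinate axes. Let $m(\rho)$
be its depth there below the radial quadratic solution. We prove
\[
 m(\rho)\le C\bigl(m((1-\ell)\rho)
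   +\ell\,m((1-\ell)^{-2}\rho)+\rho^2\bigr)
\]
with $C$ independent of $\ell$. Because of the factor $\ell$, a
doubling bound passes from the boundary to all smaller radii. This
lets us normalize $m(1)=1$ and still obtain polynomial bounds.
The hypothesis $k<n$ enters through a barrier $e^tU(|x'|)$, suggested
by Warren's formula, in which $U$ has subexponential growth.

To prove smoothness, we start a martingale at a supposed singular
point and show that $u$ fluctuates at most linearly along it. The same
barrier forces the martingale into a region where $u$ grows
quadratically, which is a contradiction.

Section~\ref{sec:construction} proves Theorem~\ref{thm:general}, and
Section~\ref{sec:regularity} proves Theorem~\ref{thm:main}.
The appendix contains an algebraic lemma.

\section{Construction of entire solutions}\label{sec:construction}

\subsection{Preliminaries}

Assume \eqref{eq:structure} and $\Gamma\neq\Gamma_n$. The cone
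$\Gamma$ is stable under addition of nonnegative vectors, so it
contains $(1,\dots,1,0)$. Let $d$ be the least integer such that the
vector with $d-1$ entries equal to one, and all others zero, lies in
$\Gamma$. Then $2\le d\le n$, and $d=k+1$ when $\Gamma=\Gamma_k$.
The operator $f(\lambda_1,\dots,\lambda_d,0,\dots,0)$ satisfies
\eqref{eq:structure} in dimension $d$, and its solutions extend to
$\R^n$ by dummy variables. We may therefore assume $n=d$. Then
\begin{equation}\label{eq:cone}
 \lambda_i+\lambda_j>0\quad(\lambda\in\Gamma,\ i\ne j),\qquad
 (1,\dots,1,-b)\in\Gamma\quad\text{for some }b\in(0,1).
\end{equation}
Indeed, if $\lambda_{n-1}+\lambda_n\le0$, averaging these two entries
and then increasing all entries gives $(t,\dots,t,0,0)\in\Gamma$,
contrary to the choice of $d$. The second assertion holds because
$\Gamma$ is open. By \eqref{eq:cone}, admissible functions are
subharmonic on every affine subspace of dimension at least two.

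Multiplying solutions by a constant, we also assume $F(I)=1$. Thus
$q(x)=|x|^2/2$ is a solution. On a ball, the equation $F(D^2u)=c>0$
with smooth boundary values has a unique admissible solution, which is
smooth up to the boundary. See \cite{CNS} for $\sigma_k$ and
\cite{Tru95,Guan} in general. Constants in this section depend only
on $f$.

The next estimate is known for $\sigma_k$ \cite{Tru97}. We adapt the
two-point proof of \cite[Section~2.2]{LMZ}, which is in the spirit of
\cite{IL}.

\begin{lemma}\label{lem:lip}
If $u$ is smooth and admissible in $\overline{B_r(x_0)}$ and $F(D^2u)$
is constant, then $|Du(x_0)|\le40n\,r^{-1}\osc_{B_r(x_0)}u$.
\end{lemma}

\begin{proof}
We first observe that
\begin{equation}\label{eq:negative}
 DF(A)[e,e]\ge\frac1{2n}\tr DF(A)
 \quad\text{if }A\in\Gamma,\ |e|=1,\ A[e,e]\le0.
\end{equation}
Indeed, the least eigenvalue $\lambda_n$ of $A$ is nonpositive, and by
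\eqref{eq:cone} the others exceed $|\lambda_n|$. Hence $e_n^2\ge1/2$
in an eigenbasis. By concavity and permutation invariance,
$\partial_nf$ is the largest of the $\partial_if$. This gives
\eqref{eq:negative}.

Rescale so that $x_0=0$ and $r=\osc u=1$. Put $K=40n$ and
$\phi(s)=s-s^2/4$. If $|Du(0)|>K$, then
\[
 u(x)-u(y)-K\phi(|x-y|)-|x|^2-|y|^2
\]
has a positive maximum on $\overline{B_1}\times\overline{B_1}$,
attained at an interior pair $x\ne y$. Let $e=(x-y)/|x-y|$,
$Q=I-2e\otimes e$, $A=D^2u(x)$ and $B=D^2u(y)$. The second derivative
test in the directions $(e,0)$ and $(z,Qz)$ gives
\[
 A[e,e]\le2-\tfrac K2,\qquad
 QBQ\ge A+2Ke\otimes e-4I\ge A+V,
\]
where $V=\frac K4e\otimes e-4I$. We have $(A+tV)[e,e]\le0$ for
$0\le t\le1$. By \eqref{eq:negative}, $F(A+tV)$ is strictly increasing
while $A+tV\in\Gamma$. Since $F=0$ on $\partial\Gamma$, the whole
segment lies in $\Gamma$. Thus $F(B)\ge F(A+V)>F(A)$, a contradiction.
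\end{proof}

\subsection{Barriers}

By a \emph{barrier} we mean a continuous function that is locally the
maximum of finitely many smooth functions with Hessians in
$\overline\Gamma$. This class contains the affine functions. It is
stable under sums, positive multiples, rigid motions and dilations.

\begin{lemma}\label{lem:comparison}
Let $D$ be bounded and open, let $u\in C^2(\overline D)$ be an
admissible solution of $F(D^2u)=1$, and set $v=u-q$. Then $v$ attains
its maximum on $\partial D$. If $\psi$ is a barrier and $\psi\le v$ on
$\partial D$, then $\psi\le v$ in $D$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$. At an interior maximum of $u-(1-\varepsilon)q$
we would have $F(D^2u)\le1-\varepsilon$. At an interior maximum of
$\psi+(1+\varepsilon)q-u$ we would have
$D^2u-(1+\varepsilon)I\in\overline\Gamma$, and so
$F(D^2u)\ge1+\varepsilon$ by concavity and homogeneity. Now let
$\varepsilon\to0$.
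\end{proof}

Write $x=(x_1,x')$, and let $\mathcal V=\{\pm e_1,\dots,\pm e_n\}$.
The open cones
\[
 \K_e=\{x:x\cdot e>|x|/\sqrt2\},\qquad e\in\mathcal V,
\]
are pairwise disjoint. In $\K_e$ we have $x\cdot e=|x|_\infty$.

\begin{lemma}\label{lem:barriers}
There are barriers $\psi_1,\psi_2$ on $\R^n$ and numbers $1<t_1<t_2$
such that
\begin{enumerate}
\item[(i)] $\psi_1(0)>0$, and $\psi_1(e)<0$ for all $e\in\mathcal V$;
\item[(ii)] in $\overline{\K_{e_1}}$, we have $\psi_2\le0$ where
$x_1\in\{1,t_2\}$, and $\psi_2\ge1$ where $x_1=t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a continuous function $U$ such that
\begin{equation}\label{eq:tube}
 e^{x_1}U(|x'|)\text{ is a barrier},\qquad
 -1=U(0)\le U(r)\le C\exp(Kr^{1-b}).
\end{equation}
Let $U_0(r)=r^2-a^2$. For $|x'|\le3a$, the Hessian of
$e^{x_1}U_0(|x'|)$ is $e^{x_1}(\diag(0,2,\dots,2)+O(a))$. Fix $a>0$ so
small that it lies in $\Gamma$.

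Next let $U_1(r)=\eta\exp(Kr^{1-b})$, $y=U_1'/U_1=K(1-b)r^{-b}$ and
$\kappa=y/r$. The Hessian of $e^{x_1}U_1(|x'|)$, divided by the
function, has the eigenvalue $\kappa$ with multiplicity $n-2$,
together with the block
\[
 \begin{pmatrix}1&y\\y&y^2-b\kappa\end{pmatrix}.
\]
The smaller eigenvalue of this block is at least $-b\kappa$. The
larger is at least $y^2-b\kappa$, which exceeds $\kappa$ when
$ry\ge2$. By \eqref{eq:cone}, the Hessian lies in $\Gamma$ for
$r\ge2a$ if $K$ is large. Choose $\eta$ so that
$U_1(2a)=U_0(2a)/2$, and $K$ so large that also $U_1(3a)>U_0(3a)$.
Define $a^2U$ to be $U_0$ on $[0,2a]$, $\max\{U_0,U_1\}$ on $[2a,3a]$,
and $U_1$ on $[3a,\infty)$. This proves \eqref{eq:tube}.

For (i), consider
\[
 \psi_1(x)=\frac12+\sum_{e\in\mathcal V}
 \exp\bigl(J(x\cdot e-1)\bigr)\,U\bigl(J|x-(x\cdot e)e|\bigr).
\]
As $J\to\infty$, \eqref{eq:tube} gives $\psi_1(0)\to1/2$ and
$\psi_1(e)\to-1/2$ for $e\in\mathcal V$.

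For (ii), let $\psi(x)=e^{-x_1}U(|x'|)-x_1/8$. On $\{x_1=2\}$ we have
$\psi\ge-1/2$. On the disc $\{x_1=t,\ |x'|\le t\}$ we have
$\psi\le-3/4$, both for small $t=t_0>0$ and for all large $t$. Take
$\psi_2(x)=4\psi(t_0x)+3$, $t_1=2/t_0$, and $t_2$ large.
\end{proof}

\subsection{Uniform growth estimates}

\begin{proposition}\label{prop:balls}
There are $C$ and $N$ such that, for every $R>1$, the equation
$F(D^2u)=1$ has a symmetric admissible solution
$u\in C^\infty(\overline{B_R})$ with
\begin{gather}
 u(0)=0,\qquad u(e_1)=-\tfrac12,\label{eq:normal}\\
 |u(x)|\le C(1+|x|)^N\quad\text{for }|x|\le R/C,\label{eq:upper}\\
 u(x)\ge\frac{|x|^2}{2n}\quad\text{for }
 x\in B_R\setminus\bigcup_{e\in\mathcal V}\K_e.\label{eq:lower}
\end{gather}
\end{proposition}

\begin{proof}
For $\Lambda\ge0$, solve the equation in $B_R$ with boundary values
$-\Lambda\sum_i(x_i/R)^4$, and subtract the value at the origin. Call
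the result $u$. It is symmetric by uniqueness. For $0\le\rho\le R$ and
$0\le\vartheta\le\pi/4$, set
\[
 v=u-q,\quad z_\vartheta=e_1\cos\vartheta+e_2\sin\vartheta,\quad
 p_\vartheta(\rho)=v(\rho z_\vartheta),\quad m(\rho)=-p_0(\rho).
\]
All constants below are independent of $\Lambda$ and $R$.

\smallskip\noindent\emph{Step 1. Monotonicity on spheres.}
For $i\ne j$, the function $w=x_i\partial_ju-x_j\partial_iu$ solves
the linearized equation, by rotation invariance. It vanishes on
$\{x_j=0\}$ and on $\{x_j=x_i\}$. On $\partial B_R$ it equals
$4\Lambda R^{-4}x_ix_j(x_i^2-x_j^2)$. By the maximum principle,
$w\ge0$ where $0\le x_j\le x_i$. Hence $v$ does not decrease when two
of the numbers $x_i^2$ are moved closer together with their sum fixed.

If $|x|=\rho$ and $|x|_\infty\le\rho\cos\vartheta$, then
$(x_1^2,\dots,x_n^2)$ is majorized by
$\rho^2(\cos^2\vartheta,\sin^2\vartheta,0,\dots,0)$. It is therefore
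obtained from that vector by finitely many such moves and a
permutation. Thus
\begin{equation}\label{eq:schur}
 v(x)\ge p_\vartheta(\rho)\quad
 \text{if }|x|=\rho,\ |x|_\infty\le\rho\cos\vartheta.
\end{equation}
In particular, $p_\vartheta$ is nondecreasing in $\vartheta$, and
$-m(\rho)$ is the minimum of $v$ on $\partial B_\rho$. By
Lemma~\ref{lem:comparison}, $v\ge-m(\rho)$ in $B_\rho$. So $m$ is
nonnegative and nondecreasing.

\smallskip\noindent\emph{Step 2. Upper bounds near the axes.}
Fix $\delta\in(0,\pi/8)$ such that $\psi_1\le0$ at all unit vectors
within angle $2\delta$ of $\mathcal V$. Choose $C_1>0$ with
$\psi_1\le C_1\psi_1(0)$ on $\partial B_1$. By \eqref{eq:schur},
\[
 v(x)\ge-m(\rho)+\bigl(p_{2\delta}(\rho)+m(\rho)\bigr)
 \frac{\psi_1(x/\rho)}{C_1\psi_1(0)}
\]
on $\partial B_\rho$, and hence in $B_\rho$. Since $v(0)=0$,
\begin{equation}\label{eq:first}
 p_{2\delta}(\rho)+m(\rho)\le C_1m(\rho).
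\end{equation}

A unit vector within angle $\delta$ of $\mathcal V$ makes an angle of
at least $\delta$ with $z_{2\delta}$. Thus \eqref{eq:schur} also gives
\[
 v(x)\ge p_\delta(\rho)-\bigl(p_\delta(\rho)+m(\rho)\bigr)
 \frac{1-x\cdot z_{2\delta}/\rho}{1-\cos\delta}
\]
on $\partial B_\rho$. The right side is affine, so the inequality
holds in $B_\rho$. Evaluate it at $(1-\ell)\rho z_{2\delta}$, and use
\eqref{eq:first} at the radii $\rho$ and $(1-\ell)\rho$. We obtain
\begin{equation}\label{eq:second}
 p_\delta(\rho)\le C_1m((1-\ell)\rho)+C\ell\,m(\rho),
 \qquad0\le\ell<1.
\end{equation}

\smallskip\noindent\emph{Step 3. An inequality between three radii.}
Let $\ell>0$ be small, $s=1-\ell$, and $0<\rho\le s^2R$. Put
$h=(s^{-2}-1)\rho$, so that $2\ell\rho\le h\le3\ell\rho$. In the plane
spanned by $e_1$ and $e_2$, let $D$ be the closed disc with center
$\rho e_1$ and radius $h$. For small $\ell$, it lies within angle
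$\delta$ of $e_1$. If $x\in D$, then $\rho-h=(1-\ell')|x|$ for some
$\ell'\in[0,6\ell]$. Step~1 and \eqref{eq:second} give
\[
 v\le H:=C_1m(s\rho)+C\ell\,m(\rho/s^2)\quad\text{in }D.
\]
On the slit $\{te_1:\rho\le t\le\rho+h\}$ we have $v\le-m(\rho)$.

The function $v+|x-\rho e_1|^2/2$ differs from $u$ by an affine
function, so it is subharmonic in $D$. The point $s\rho e_1$ is within
$h/2$ of the center. Seen from this point, the slit has harmonic
measure at least an absolute constant $\omega>0$. Therefore
\[
 -m(s\rho)=v(s\rho e_1)\le H+\tfrac12h^2-\omega\,m(\rho).
\]
For the nondecreasing function $M(\rho)=m(\rho)+\rho^2$, this yields
\begin{equation}\label{eq:three}
 M(\rho)\le C_2\bigl(M(s\rho)+\ell\,M(\rho/s^2)\bigr),
\end{equation}
with $C_2\ge1$ independent of $\ell$.

\smallskip\noindent\emph{Step 4. Doubling and the choice of $\Lambda$.}
At $\rho=R$, \eqref{eq:first} reads
\begin{equation}\label{eq:Lambda}
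 \tfrac12\Lambda\sin^2(4\delta)\le C_1m(R).
\end{equation}
Since $1-t^4\le4(1-t)$, we have $u(x)\le u(Re_1)+4\Lambda(1-x_1/R)$ on
$\partial B_R$. By subharmonicity, this holds in $B_R$. Taking
$x=s^2Re_1$ and using \eqref{eq:Lambda}, we get
\[
 M(R)-M(s^2R)\le C\ell(\Lambda+R^2)\le C_3\ell\,M(R).
\]
Set $K=2C_2$, and fix $\ell$ so small that also $C_3\ell\le1/2$ and
$C_2K^2\ell\le1/2$. Write $M_j=M(s^jR)$. We claim that
$M_j\le KM_{j+1}$ for all $j\ge0$. For $j=0,1$, this follows from
$M_0\le2M_2$. If it holds for $j-2$ and $j-1$, then \eqref{eq:three}
gives
\[
 M_j\le C_2M_{j+1}+C_2K^2\ell M_j\le C_2M_{j+1}+\tfrac12M_j,
\]
which proves the claim. Choosing $N\ge2$ with $s^{-N}\ge K$, we obtain
\begin{equation}\label{eq:doubling}
 M(\rho)\le K^2\rho^NM(1),\qquad1\le\rho\le R.
\end{equation}

For fixed $R$, the number $m(1)$ depends continuously on $\Lambda$, by
comparison. It vanishes when $\Lambda=0$. By \eqref{eq:Lambda} and
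\eqref{eq:doubling}, it tends to infinity with $\Lambda$. Fix
$\Lambda$ so that $m(1)=1$. Then \eqref{eq:normal} holds, and
\begin{equation}\label{eq:depth}
 m(\rho)\le C(1+\rho)^N,\qquad0\le\rho\le R.
\end{equation}
This gives the lower bound in \eqref{eq:upper}.

\smallskip\noindent\emph{Step 5. Bounds away from the axes.}
Let $P(\rho)=u(\rho z_{\pi/4})$. By Step~1 and subharmonicity,
$P(\rho)$ is the maximum of $u$ on the disc of radius $\rho$ in any
coordinate two-plane. In particular, $P$ is nondecreasing. We claim
that
\begin{equation}\label{eq:simplex}
 u(x)\le P(|x|_1)\quad\text{if }|x|_1:=\textstyle\sum_i|x_i|\le R.
\end{equation}
By symmetry, we may assume that $x$ lies in the simplex
$\{y:y_i\ge0,\ \sum y_i=|x|_1\}$. The function $u$ is subharmonic on
each face of dimension at least two. Its maximum over the simplex is
therefore attained on an edge. Each edge lies in a coordinate disc of
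radius $|x|_1$, which proves \eqref{eq:simplex}.

By Lemma~\ref{lem:comparison}, there is a point of
$\partial B_{\rho/\sqrt n}$ where $u\ge q$. Hence
$P(\rho)\ge\rho^2/(2n)$ by \eqref{eq:simplex}. Outside the cones
$\K_e$, \eqref{eq:schur} gives $u(x)\ge P(|x|)$. This proves
\eqref{eq:lower}.

It remains to bound $P$ from above. Let $0<2t_2\rho\le R$, and put
\[
 G=\{x\in\K_{e_1}:\rho<x_1<t_2\rho\},\quad
 \mu=m(2t_2\rho),\quad A=P(\rho)-t_2^2\rho^2+\mu.
\]
We have $v\ge-\mu$ in $\overline G$, and $v\ge A-\mu$ on
$\partial G\cap\partial\K_{e_1}$. Let $C_4$ be the maximum of
$\psi_2(x/\rho)$ on $\overline G$, which does not depend on $\rho$.
If $A>0$, Lemmas~\ref{lem:comparison} and~\ref{lem:barriers} give
$v(x)\ge-\mu+A\psi_2(x/\rho)/C_4$ in $G$. Since $v(t_1\rho e_1)\le0$,
it follows that $A\le C_4\mu$. In all cases,
$P(\rho)\le C(\mu+\rho^2)$. Together with \eqref{eq:depth} and
\eqref{eq:simplex}, this completes the proof of \eqref{eq:upper}.
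\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $R\to\infty$ in Proposition~\ref{prop:balls}. By \eqref{eq:upper}
and Lemma~\ref{lem:lip}, a sequence $u_j$ of these solutions converges
locally uniformly to a locally Lipschitz viscosity solution $u$.
The limit is symmetric and satisfies
\eqref{eq:normal}--\eqref{eq:lower} with $R=\infty$.
A symmetric polynomial of degree at most two that vanishes at the
origin has the form $c|x|^2$. Here \eqref{eq:normal} would force
$c<0$, whereas \eqref{eq:lower} would force $c>0$.
\end{proof}

\section{Regularity of the limit}\label{sec:regularity}

From now on, $k\ge2$, $n=k+1$ and $\Gamma=\Gamma_k$. Multiply the
functions $u_j$ and $u$ just constructed by a positive constant, so
that $\sigma_k(D^2u_j)=1$. We prove that $u$ is smooth. For $k=2$, this
also follows from the interior estimate of Li--Wu \cite{LW}.

Write $a:A=\tr(aA)$, and let
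\[
 \Gamma^*=\{a:\ a:A\ge0\text{ for all }A\in\Gamma_k\},\qquad
 \mathcal C=\{a\in\Gamma^*:\tr a=1\}.
\]
The set $\mathcal C$ is compact and convex, and its elements are
positive semidefinite. The Newton tensor $T(A)=D_A\sigma_k(A)$ is
positive definite on $\Gamma_k$, has trace $2\sigma_{k-1}(A)$, and is
divergence free when $A$ is a Hessian. G\aa rding's inequality states
that
\begin{equation}\label{eq:garding}
 T(A):A'\ge k\,\sigma_k(A)^{1-1/k}\sigma_k(A')^{1/k}
 \qquad(A,A'\in\Gamma_k).
\end{equation}
In particular, $T(A)\in\Gamma^*$. See \cite[Section~2]{Wang} for these
facts.

\subsection{Separation}

Fix a ball $B=B_R$. Let $Z$ be the set of $x\in B$ such that
$w(x)\le u(x)$ for every admissible $w\in C^\infty(\overline B)$ with
$w<u$ on $\partial B$. It is relatively closed. Regularity by
separation from such functions goes back to \cite{CW}; see also
\cite{LW,Lyu}. Put $\varepsilon_j=\sup_B|u_j-u|+1/j$. By definition
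of $Z$,
\begin{equation}\label{eq:onZ}
 w\le u+2\varepsilon_j\text{ on }Z\quad
 \text{if $w\in C^\infty(\overline B)$ is admissible and $w=u_j$ on }
 \partial B.
\end{equation}

\begin{lemma}\label{lem:Z}
The function $u$ is smooth in $B\setminus Z$, and $Z$ has Lebesgue
measure zero.
\end{lemma}

\begin{proof}
If $x\in B\setminus Z$, choose an admissible $w$ with $w<u$ on
$\partial B$ and $w(x)>u(x)$. For large $j$, the set $\{w>u_j\}$ is
relatively compact in $B$. The Pogorelov estimate of Chou--Wang
\cite{CW}, \cite[Section~4]{Wang} states that
$(w-u_j)^4|D^2u_j|\le C$ on this set, where $C$ depends only on $n$,
$k$ and $\sup_B(|Dw|+|Du_j|)$. By Lemma~\ref{lem:lip}, $C$ is
independent of $j$. The Evans--Krylov and Schauder estimates now show
that $u$ is smooth near $x$.

Let $v_j$ solve $\sigma_k(D^2v_j)=2^{-k}$ in $B$, with $v_j=u_j$ on
$\partial B$. Then $u_j\le v_j\le\max_{\partial B}u_j$. Put
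$g=v_j-u_j+\varepsilon_j>0$ and $T=T(D^2v_j)$. By \eqref{eq:garding},
$-\operatorname{div}(TDg)\ge k2^{-k}$. For $\eta\in C_c^\infty(B)$, we
use Moser's test function $\eta^2/g$ and obtain
\[
 k2^{-k}\int\frac{\eta^2}g\le\int T[D\eta,D\eta]
 \le2\int|D\eta|^2\sigma_{k-1}(D^2v_j)\le C.
\]
The last bound is uniform in $j$ by \cite[Theorem~3.1]{TW}, which
controls local Hessian integrals by the supremum norm. By
\eqref{eq:onZ}, $g\le4\varepsilon_j$ on $Z$. Hence
$\int_Z\eta^2\le C\varepsilon_j\to0$.
\end{proof}

\subsection{Martingales from a singular point}

An \emph{admissible martingale} is a continuous martingale $X$ in
$\R^n$ with $d\langle X\rangle_t=a_t\,dt$ and $a_t\in\mathcal C$.
For $|X_0|<\rho$, its exit time $\tau_\rho$ from $B_\rho$ satisfies
$\E\tau_\rho\le\rho^2$, since $|X_t|^2-t$ is a martingale.

Let $\psi$ be $u$, a translate of $u$, or a barrier. The
mollifications of $\psi$ have Hessians in $\overline{\Gamma_k}$
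\cite[Section~2]{TW}. By It\^o's formula, $\psi(Y)$ is a submartingale
whenever $Y$ is a bounded continuous martingale whose covariance
density lies in $\Gamma^*$.

The control interpretation of concave equations is classical
\cite{Kry}; for the formulation by laws of martingales, see \cite{LR}.
The perturbation in Step~2 below is related to Krylov's
quasiderivatives \cite{Kry04}. It rests on the following fact, which
is proved in the appendix.

\begin{lemma}\label{lem:algebra}
For $z\in\R^n$ and $J\ge1$, let $\mathcal C_J(z)$ be the closed set of
$a\in\mathcal C$ such that
\[
 a+\varepsilon(z\otimes a\zeta+a\zeta\otimes z)
 +J\varepsilon^2z\otimes z\in\Gamma^*
 \quad\text{for all }|\zeta|\le1,\ 0\le\varepsilon\le1/J.
\]
If $a\in\mathcal C$ and $z\notin\ran a$, then $a\in\mathcal C_J(z)$
for all sufficiently large $J$.
\end{lemma}

\begin{proposition}\label{prop:martingale}
Suppose that $u$ is not smooth in any neighborhood of $x_0$. Let $L_0$
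be the Lipschitz constant of $u$ in $B_1(x_0)$. For every $R>|x_0|$,
there is an admissible martingale $X$ with $X_0=x_0$ such that
\begin{equation}\label{eq:variance}
 \E\bigl(u(X_\theta)-u(x_0)\bigr)^2\le L_0^2R^2
 \quad\text{for every stopping time }\theta\le\tau_R.
\end{equation}
\end{proposition}

\begin{proof}
Write $B=B_R$ and $\tau=\tau_R$, and let $L$ be the Lipschitz constant
of $u$ in $B_{R+1}$. By Lemma~\ref{lem:Z}, $x_0\in Z$.

\smallskip\noindent\emph{Step 1. Choice of the martingale.}
Let $\mathcal P$ be the convex set of laws of admissible martingales
starting at $x_0$. It is weakly compact. Indeed, tightness follows
from $\tr a_t=1$, and the conditions that $X$ be a martingale and that
$\langle X\rangle_t-\langle X\rangle_s\in(t-s)\mathcal C$ pass to weak
limits. Every law in $\mathcal P$ has $\E u(X_\tau)\ge u(x_0)$. Let
$\mathcal P_0$ consist of those for which equality holds. Under such a
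law, $u(X_{t\wedge\tau})$ is a martingale.

Suppose that $\PP_j\to\PP$ in $\mathcal P$ and that
\begin{equation}\label{eq:closed}
 \limsup_j\E_ju(X_{\tau_\rho})\le u(x_0)
 \quad\text{for }|x_0|<\rho<R.
\end{equation}
For all but countably many $\rho$, the exit time $\tau_\rho$ is a
continuous function of the path, $\PP$-almost surely
\cite[Chapter~VI]{JS}. For these radii,
$\E u(X_{\tau_\rho})\le u(x_0)$. Letting $\rho\uparrow R$ gives
$\PP\in\mathcal P_0$. In particular, $\mathcal P_0$ is compact.

To see that it is nonempty, let $h_j$ solve $\sigma_k(D^2h_j)=1/j$ in
$B$, with $h_j=u_j$ on $\partial B$. Put
$a^j=T(D^2h_j)/\tr T(D^2h_j)$, and extend it outside $B$ by radial
projection. Let $\PP_j\in\mathcal P$ be the law of the diffusion with
covariance $a^j$. By Maclaurin's inequality,
$a^j:D^2h_j\le Cj^{-1/k}$. Since $u_j\le h_j$, It\^o's formula and
\eqref{eq:onZ} give
\[
 \E_ju(X_{\tau_\rho})\le h_j(x_0)+\varepsilon_j+Cj^{-1/k}R^2
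 \le u(x_0)+o(1).
\]
So \eqref{eq:closed} holds, and every limit point belongs to
$\mathcal P_0$.

Choose an extreme point $\PP$ of $\mathcal P_0$. The set
$\mathcal P_0$ is a face of $\mathcal P$. Quadratic variation is
unchanged under an absolutely continuous change of measure. Hence
$\mathcal P$ is in turn a face of the set of all laws under which the
coordinate process $X$ is a local martingale, and $\PP$ is extreme in
that set. We now use the Jacod--Yor theorem \cite[Chapter~XI]{Jac}.
It states that, under such an extreme law, the initial $\sigma$-field
of the usual augmented filtration $(\mathcal F_t)$ is trivial, and
every local martingale is a constant plus a stochastic integral with
respect to $X$. In particular,
\begin{equation}\label{eq:xi}
 u(X_{t\wedge\tau})=u(x_0)+\int_0^{t\wedge\tau}\xi_s\cdot dX_s
\end{equation}
for a predictable process $\xi$. From now on, $X$ is stopped at
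$\tau$. The phrase ``almost everywhere'' refers to $dt\otimes d\PP$ on
$\{t<\tau\}$.

If $w\in C^\infty(\overline B)$ is admissible and $w<u$ on
$\partial B$, then $(w-u)(X)$ is a bounded submartingale with negative
final value. It is therefore never positive. Countably many sets
$\{w>u\}$ cover $B\setminus Z$, so $X_t\in Z$ for $t<\tau$. Krylov's
estimate \cite[Chapter~2, Section~2]{Kry} gives
\[
 \E\int_0^\tau(\det a_t)^{1/n}\mathbf 1_Z(X_t)\,dt\le C|Z|^{1/n}=0.
\]
Thus $a_t$ is singular almost everywhere.

\smallskip\noindent\emph{Step 2. A lower bound for directional
derivatives.} Set
\[
 \phi_t(z)=\limsup_{r\downarrow0}\frac{u(X_t+rz)-u(X_t)}r.
\]
This function of $z$ is positively homogeneous and $L$-Lipschitz.
We claim that, for each $t>0$, almost surely
\begin{equation}\label{eq:dini}
 \phi_t(z)\ge-L_0|z|\quad\text{for all }z\in\R^n.
\end{equation}
By Fubini's theorem, Lebesgue almost every $z$ has the property that
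$z\notin\ran a_s$ almost everywhere. It suffices to prove
\eqref{eq:dini} for one such $z$ at a time, with $|z|\le1$.

Let $\beta$ be a predictable process that vanishes after
$t\wedge\tau$, and let $\mathcal E(\beta)$ be the stochastic
exponential of $\int\beta\cdot dX$. Assume first that $|\beta|\le J$,
and that $\beta_s=0$ unless $a_s\in\mathcal C_J(z)$. Adjoin an
independent scalar Brownian motion $W$, and define $S$ by
\[
 dS=S(\beta\cdot dX+\gamma\,dW),\qquad S_0=1,\qquad
 \gamma=\bigl(J|\beta|^2-a[\beta,\beta]\bigr)^{1/2}.
\]
For $0<r<J^{-2}$, let $\theta_r$ be the first time at which
$rS=J^{-2}$, and put $Y_s=X_s+rS_{s\wedge\theta_r}z$. Before
$\theta_r\wedge\tau$, the covariance density of $Y$ is
\[
 a+rS(z\otimes a\beta+a\beta\otimes z)+Jr^2S^2|\beta|^2z\otimes z.
\]
It lies in $\Gamma^*$, because $rS|\beta|\le1/J$. Afterwards it is $a$
or zero. Thus $u(Y)$ is a submartingale, while $u(X)$ is a martingale.
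Consequently,
\[
 \E\,\frac{u(Y_t)-u(X_t)}r\ge\frac{u(x_0+rz)-u(x_0)}r\ge-L_0|z|.
\]
The quotient on the left is dominated by the integrable variable
$L\sup_{s\le t}S_s$. Its upper limit as $r\to0$ is $S_t\phi_t(z)$.
Moreover, the conditional expectation of $S_t$ given $X$ is
$\mathcal E(\beta)_t$. Fatou's lemma yields
\begin{equation}\label{eq:tilt}
 \E\bigl[\mathcal E(\beta)_t\,(\phi_t(z)+L_0|z|)\bigr]\ge0.
\end{equation}

Now let $G=\varepsilon+\mathbf 1_{\{\phi_t(z)<-L_0|z|\}}$ with
$\varepsilon>0$. This variable is
$\mathcal F_{t\wedge\tau}$-measurable. By Step~1,
$G/\E G=\mathcal E(\beta)_t$ for some predictable $\beta$ that
vanishes after $t\wedge\tau$ and has $\int a[\beta,\beta]\,ds<\infty$.
Put
\[
 \beta^J=\beta\,\mathbf 1_{\{|\beta|\le J,\ a\in\mathcal C_J(z)\}}.
\]
By Lemma~\ref{lem:algebra} and dominated convergence,
$\int a[\beta-\beta^J,\beta-\beta^J]\,ds\to0$ almost surely. Hence
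$\mathcal E(\beta^J)_t\to\mathcal E(\beta)_t$ in probability. These
variables are nonnegative with mean one, so they also converge in
$L^1$. Thus \eqref{eq:tilt} holds for $\beta$, that is,
$\E[G(\phi_t(z)+L_0|z|)]\ge0$. Letting $\varepsilon\to0$ proves
\eqref{eq:dini}.

\smallskip\noindent\emph{Step 3. Identification of the integrand.}
Let $\chi\in C_c^\infty(B_1)$ be a probability density. For $0<r\le1$,
put $u^\chi_r(x)=\int u(x+ry)\chi(y)\,dy$. The process
$V=(u^\chi_r-u)(X)+Lr$ is a continuous submartingale with values in
$[0,2Lr]$. It\^o's formula for $V^2$ and \eqref{eq:xi} give
\[
 \E\int_0^\tau\bigl|a_t^{1/2}(Du_r^\chi(X_t)-\xi_t)\bigr|^2dt
 =\E\langle V\rangle_\infty\le4L^2r^2.
\]
Sum over $r=1/i$, $i=1,2,\dots$. Then, almost everywhere,
\begin{equation}\label{eq:blowup}
 a_t\bigl(Du_{1/i}^\chi(X_t)-\xi_t\bigr)\to0\quad\text{as }i\to\infty,
\end{equation}
for all $\chi$ in a countable $L^1$-dense family of such densities.

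At such a point, let $u_0$ be a uniform limit on $B_1$ of the
functions $(u(X_t+ry)-u(X_t))/r$ along a sequence $r\to0$. Since $u$
is Lipschitz, we may take these radii of the form $1/i$. By
\eqref{eq:blowup}, $\partial_zu_0=\xi_t\cdot z$ in $B_1$ for every
$z\in\ran a_t$. As $u_0(0)=0$, it follows that
$\phi_t(z)=\xi_t\cdot z$ on $\ran a_t$. Applying \eqref{eq:dini} to
$\pm z$, we get $|\xi_t\cdot z|\le L_0|z|$ on $\ran a_t$. Therefore
$a_t[\xi_t,\xi_t]\le L_0^2$ almost everywhere. Now \eqref{eq:variance}
follows from \eqref{eq:xi} and $\E\tau\le R^2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $u$ is not smooth near some point $x_0$. Let
$\rho>|x_0|$ and $R=2\sqrt n\,t_2\rho$, and take $X$ from
Proposition~\ref{prop:martingale}. Set
\[
 G=\bigcup_{e\in\mathcal V}\{x\in\K_e:\rho<|x|_\infty<t_2\rho\}.
\]
Let $\theta_1$ be the first time at which $|X|_\infty=t_1\rho$, and
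let $\theta_2=\inf\{t\ge\theta_1:X_t\notin G\}$. Then
$\theta_2\le\tau_R$ and $|X_{\theta_2}|\ge\rho$. Let $\Omega_0$ be the
event that $X_{\theta_2}$ lies in none of the cones $\K_e$.

If $X_{\theta_1}\notin G$, then $\Omega_0$ occurs. If
$X_{\theta_1}\in\K_{e_1}$, then $X$ stays in $\overline{\K_{e_1}}$
until $\theta_2$, because the cones are disjoint. Outside $\Omega_0$,
the first coordinate of $X_{\theta_2}$ is then $\rho$ or $t_2\rho$.
By Lemma~\ref{lem:barriers}(ii) and optional stopping, on the event
$\{X_{\theta_1}\in\K_{e_1}\}$ we have
\[
 1\le\psi_2(X_{\theta_1}/\rho)
 \le\E\bigl[\psi_2(X_{\theta_2}/\rho)\mid\mathcal F_{\theta_1}\bigr]
 \le C_4\,\PP(\Omega_0\mid\mathcal F_{\theta_1}).
\]
The other cones are treated in the same way. Hence
$\PP(\Omega_0)\ge1/C_4$, uniformly in $\rho$.

On $\Omega_0$, \eqref{eq:lower} gives $u(X_{\theta_2})\ge c\rho^2$ with
$c=c(k)>0$. For large $\rho$, \eqref{eq:variance} therefore implies
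\[
 C_4^{-1}\bigl(c\rho^2-u(x_0)\bigr)^2\le4n\,t_2^2L_0^2\rho^2.
\]
Since $L_0$ does not depend on $\rho$, this is impossible as
$\rho\to\infty$.

Thus $u$ is smooth on $\R^{k+1}$. It solves $\sigma_k(D^2u)=1$ with
$D^2u\in\overline{\Gamma_k}$, and so $D^2u\in\Gamma_k$. The equation is
elliptic and analytic, so $u$ is real analytic. The other properties
were established in Section~\ref{sec:construction}. Adding dummy
variables gives the theorem in every dimension larger than $k$.
\end{proof}

\section*{Appendix. Perturbations in the dual cone}

\begin{proof}[Proof of Lemma~\ref{lem:algebra}]
For a subspace $W\subset\R^n$ of dimension $w\ge2$, let $\Gamma(W)$ be
the cone $\Gamma_{w-1}$ of quadratic forms on $W$. Restriction maps
$\Gamma_{n-1}$ into $\Gamma(W)$ \cite[Section~2]{Wang}. This map is
onto, since one can extend by a large multiple of the identity on
$W^\perp$. So a matrix supported on $W$ lies in $\Gamma^*$ exactly
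when it pairs nonnegatively with $\Gamma(W)$. Also, a form with a
negative eigenvalue lies in $\overline{\Gamma(W)}$ exactly when its
other eigenvalues are positive and $\sum_i1/\lambda_i\le0$.

Let $V=\ran a$. Since $\Gamma_{n-1}$ contains forms that are negative
in any prescribed direction, $\dim V\ge2$. Put $W=V+\R z$, and let
$e\in W$ be a unit vector orthogonal to $V$. Then $z\cdot e\ne0$.
Take $A\in\overline{\Gamma(W)}$ with operator norm one, and set
$\alpha=a:A\in[0,1]$. We claim that
\[
 \bigl|A-A[e,e]\,e\otimes e\bigr|\le C\sqrt\alpha,
 \tag{A.1}
\]
where constants may now depend on $a$ and $z$.

Let $A'$ be the restriction of $A$ to $V$, with eigenvalues $\nu_i$.
Average $A$ with its reflection across $V$, and increase the entry
$A[e,e]$ to one. This shows that $(1,\nu)\in\overline{\Gamma(W)}$.
Suppose that $A'$ has a negative eigenvalue $-\mu$. Then the remaining
eigenvalues satisfy $\nu_i\ge\mu$ and $1/\mu\ge1+\sum'1/\nu_i$. For
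$t=\mu^2/(2n)$, we have
\[
 \frac1{\mu+t}\ge\frac1\mu-\frac1{2n},\qquad
 \frac1{\nu_i-t}\le\frac1{\nu_i}+\frac1n.
\]
There are at most $n-2$ remaining eigenvalues, so
$1/(\mu+t)\ge\sum'1/(\nu_i-t)$. Hence
$A'-tI\in\overline{\Gamma(V)}$, and $\alpha\ge\mu^2/(2n)$. If
$A'\ge0$, put $\mu=0$. In either case $A'+\mu I\ge0$. Since $a$ is
positive definite on $V$,
\[
 |A'|\le C(\alpha+\mu)\le C\sqrt\alpha.
\]

For the mixed entries, let $\zeta\in V$ with $|\zeta|\le1$, and let
$Q=e\otimes\zeta-\zeta\otimes e$. By rotation invariance, the function
$\varphi(t)=(e^{tQ}ae^{-tQ}):A$ is nonnegative. Its second derivative
is bounded, so $\varphi'(0)^2\le C\varphi(0)=C\alpha$. Since
$\varphi'(0)=2A[e,a\zeta]$ and $a$ is invertible on $V$, this
completes the proof of (A.1).

We must show that
\[
 \alpha+2\varepsilon A[z,a\zeta]+J\varepsilon^2A[z,z]\ge0
 \qquad(|\zeta|\le1,\ 0\le\varepsilon\le1/J).
\]
By (A.1), $|A[z,a\zeta]|\le C\sqrt\alpha$. Since $A$ has norm one and
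nonnegative trace, (A.1) also gives $\alpha_0,c>0$ such that
$A[z,z]\ge c$ whenever $\alpha\le\alpha_0$. In that case the
expression is at least
$\alpha-C\varepsilon\sqrt\alpha+cJ\varepsilon^2$. If $\alpha>\alpha_0$,
it is at least $\alpha_0-C/J$. Both quantities are nonnegative for
large $J$, uniformly in $A$.
\end{proof}

\end{document}
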